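\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Prob}{\mathbb P}
\newcommand{\smin}{\sigma_{\min}}
\newcommand{\qed}{\hfill$\square$}
\newcommand{\head}[1]{\medskip\noindent{\em #1}}
\newcommand{\claim}[2]{\medskip\noindent{\bf #1} {\em #2}\medskip}

\title{Column-pivoted QR almost always reveals the rank\\ (proof of a nearly polynomial bound)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
QR factorization with column pivoting is the usual way to estimate the rank of a matrix and to select a representative set of its columns. Its estimates of the singular values can be wrong by exponential factors, as Kahan showed in 1966, yet such failures are hardly ever met. We prove that they are rare among matrices whose $n$ columns are independent centered normal vectors, whatever the covariance. With overwhelming probability the factorization is a strong rank-revealing one, at every rank simultaneously, within a factor $n^{O(\log\log n)}$. The bound depends neither on the covariance nor on the number of rows. We do not reach a polynomial bound, which is left as a conjecture.
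\end{abstract}

\noindent{\bf Key words.} column pivoting, rank-revealing QR factorization, pivoted Cholesky factorization, random matrix

\section{Introduction}

Since Businger and Golub introduced it in 1965 \cite{bg}, QR factorization with column pivoting (QRCP) has been the routine tool for deciding numerical rank and selecting columns. The rule is greedy: take next the column farthest from the span of those already taken. The successive distances, which form the diagonal of $R$, serve as estimates of the singular values.

A year later Kahan found matrices for which the last estimate is exponentially too large \cite{kah}. At step $k$, the general error bounds carry a factor $2^k$ \cite{ge}. Gu and Eisenstat devised a more elaborate algorithm with polynomial guarantees \cite{ge}, and it has recently been shown that the greedy rule has no such guarantee even for matrices with orthonormal rows \cite{clhd}. None of this has displaced QRCP, because it is so seldom seen to fail. Experiments on random matrices by Stewart \cite{ste}, Higham \cite{hig}, and Drma\v c and Gugercin \cite{dg} all found modest factors. See also \cite{dgty}.

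We know of no theorem that accounts for this behavior. The deterministic theory of greedy selection \cite{bin,gil} gives rates of convergence, but it cannot exclude an exponential error at a particular $k$. For random matrices, $k$ columns chosen blindly are good up to polynomial factors \cite{ddh}. The greedy rule, however, chooses after looking at the data, and among the exponentially many sets open to it some are exponentially bad.

The same difficulty arises for Gaussian elimination with partial pivoting, where it has now been overcome. Sankar proved a growth bound $n^{O(\log n)}$ \cite{san}, and Huang and Tikhomirov a polynomial one \cite{ht}. Trefethen obtained the exponent $1/2$ for the last pivot \cite{tre}, and Urschel for the whole factorization \cite{urs}. The polynomial bounds rely on the fact that elimination chooses each pivot before it has looked at the later columns. QRCP looks at every entry in its first step.\footnote{In the notation of section 2, as the ratios $d_{i+1}/d_i$ tend to zero, QRCP applied to $DG$ selects the pivots of partial pivoting applied to $G^T$. In that limit the results just cited are sharper than ours.}

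Here we analyze QRCP for independent normal columns with an arbitrary covariance, so that the singular values may have gaps or decay of any shape. A first argument, which ignores how the pivots are chosen, replaces the factor $2^k$ by $n^{O(\log n)}$. Our main theorem improves this to $n^{O(\log\log n)}$. The crux is to show that the greedy choice is nearly unbiased unless many columns are almost tied for the lead, and that such ties are rare.

\section{Problem setting and the definition of ``overwhelming probability''}

\head{Definition.} A {\em random matrix\/} is a matrix $A=DG$, where $G$ is $m\times n$ with independent $N(0,1)$ entries and $D=\operatorname{diag}(d_1,\dots,d_m)$ is fixed, with $d_1\ge\dots\ge d_m>0$.

\medskip
QRCP is unaffected by orthogonal transformations on the left and by zero rows, so this covers independent $N(0,\Sigma)$ columns for every $\Sigma\ne0$. Ties have probability zero. The result is $A\Pi=QR$, where $R$ has diagonal entries $r_1\ge r_2\ge\dots>0$ and $|r_{ij}|\le r_i$. For a given $k$ we partition $R$ into blocks $R_{11}$, $R_{12}$, $R_{22}$, with $R_{11}$ of size $k\times k$. The next definition follows \cite{ge}.

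\head{Definition.} QRCP {\em reveals the rank of $A$ within $L$\/} if for every $1\le k\le\min(m,n)$,
\[
\smin(R_{11})\ge\sigma_k(A)/L,\qquad \|R_{22}\|\le L\,\sigma_{k+1}(A),\qquad \|R_{11}^{-1}R_{12}\|\le L .
\]
In particular, every $r_k$ is then within a factor $L$ of $\sigma_k(A)$.

\head{Definition.} A statement holds {\em with overwhelming probability\/} (w.o.p.) if for every $M>0$ its constants can be chosen, depending on $M$ alone, so that it fails with probability at most $n^{-M}$ for all $n\ge n_0(M)$, all $m$, and all $D$.

\medskip
We will intersect $n^{O(1)}$ such statements without comment. The positive constants $C$ and $c$ may change from line to line. We write
\[
\ell=\log n,\qquad \tau_k^2=\sum_{i\ge k}d_i^2,\qquad H[g]=g^THg,
\]
and $D_{>k}$ is $D$ with its first $k$ diagonal entries set to zero. Eigenvalues $\lambda_i$ and singular values $\sigma_i$ are in decreasing order, padded with zeros. Throughout, $p=\lceil C\ell\rceil$, with $C$ large enough for (\ref{low}) and Lemmas 2 and 5. The constants that this $C$ must exceed do not depend on $p$.

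By {\em time $j$\/} we mean the moment after $j$ steps. The columns of $G$ chosen by then form the matrix $G_j$, and the others are {\em free}. The squared residual of a column $g$ of $G$ is a quadratic form,
\[
F_j[g]=\min_w\|D(g-G_jw)\|^2 .
\]
The next pivot $y_j$ is the free column that maximizes it, and we put $\rho_j=F_j[y_j]=r_{j+1}^2$. Then
\begin{equation}\label{upd}
F_0=D^2,\qquad F_{j+1}=F_j-F_jy_jy_j^TF_j/\rho_j .
\end{equation}
The eigenvalues of $F_j$ and $F_{j+1}$ interlace, so $\lambda_i(F_j)\ge d_{i+j}^2$.

Our basic tool allows the next several pivots to be chosen by an adversary. Union bounds of this kind over the possible pivots are used for elimination in \cite{tre}.

\claim{Lemma 1.}{For each ordered $t$-tuple of column indices, let $E\subset\mathbb R^{m\times t}$ be a set of Gaussian measure at most $\varepsilon$ that depends only on the other columns. With probability at least $1-n^t\varepsilon$, no $t$-tuple of columns of $G$ lies in its set. For tuples that are free at time $j$, the set may also depend on the first $j$ steps.}

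{\em Proof.} The first assertion is a union bound. For the second, note that deleting columns that are free at time $j$ does not change the first $j$ steps. So we may define $E$ by running the algorithm on the other columns alone.\qed

\medskip
If $H\succeq0$ and $g$ is standard normal, then $H[g]-\tr H$ lies between $-2\sqrt x\|H\|_F$ and $2\sqrt x\|H\|_F+2x\|H\|$ with probability at least $1-2e^{-x}$ \cite[Lemma 1]{lm}. So if $H$ is determined at time $j$, then w.o.p.\ all distinct free columns $g,g'$ satisfy
\begin{equation}\label{con}
\begin{gathered}
-C\sqrt\ell\,\|H\|_F\le H[g]-\tr H\le C\sqrt\ell\,\|H\|_F+C\ell\|H\|,\\
|g^THg'|\le C\ell\|H\|_F .
\end{gathered}
\end{equation}
(For the last bound, condition on $g'$.) In particular $H[g]\le2\tr H+C\ell\|H\|$, and
\begin{equation}\label{tail}
\sigma_{k+1}(A)\le\|D_{>k}G\|_F\le n\tau_{k+1}.
\end{equation}
Now let $H\preceq F_j$ be obtained by lowering the top $p$ eigenvalues of $F_j$ to $\lambda_p(F_j)$. Then $\|H\|_F\le\tr H/\sqrt p$, and (\ref{con}) gives
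\begin{equation}\label{low}
\rho_j\ge\tfrac12\sum_{i>p}\lambda_i(F_j)\ge\tfrac12\tau_{j+p+1}^2 .
\end{equation}

\section{First theorem: \boldmath$n^{\log n}$ for every covariance}

\claim{Theorem 1.}{Let QRCP be applied to a random matrix. With overwhelming probability it reveals the rank within $n^{C\log n}$.}

This follows at once from the two lemmas of this section.

Fix $h\le m$. For $j\le\min(h,n)$ let $X_j$ consist of the first $h$ rows of $G_j$, and put $V_j=(X_j^TX_j)^{-1}$. For $j<\min(h,n)$ let $x$ consist of the first $h$ entries of $y_j$, and put
\[
t_j=X_j^+x,\qquad z_j=\operatorname{dist}(x,\operatorname{range}X_j)^2,\qquad s=h-j .
\]
Block inversion gives
\begin{equation}\label{rec}
V_{j+1}=\begin{pmatrix}V_j&0\\0&0\end{pmatrix}+\frac1{z_j}\begin{pmatrix}t_j\\-1\end{pmatrix}\begin{pmatrix}t_j\\-1\end{pmatrix}^{\!T}.
\end{equation}
If $x$ were standard normal, $t_j$ would have covariance $V_j$ and $z_j$ would be a $\chi_s^2$ variable. Since $\Prob(\chi_s^2\le\varepsilon s)\le(e\varepsilon)^{s/2}$, Lemma 1 shows that w.o.p.
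\begin{equation}\label{z}
z_j\ge cs\,n^{-C/s},\qquad\text{and in particular}\qquad z_j\ge c_1s\ \text{ if }s\ge\ell .
\end{equation}

\claim{Lemma 2.}{W.o.p., $\|X_j^+\|\le e^{C\ell^2}$, and at most $p$ singular values of $X_j$ are less than $n^{-C}$.}

{\em Proof.} We use a moving barrier, in the manner of \cite{bss}. Let $\Lambda_0=1$ and $\Lambda_{j+1}=\Lambda_je^{2/(c_1s)}$, so that always $\Lambda_j\le n^C$. Put
\[
\Psi_j=\log\det(I+V_j/\Lambda_j),\qquad \psi=\tr V_j(\Lambda_{j+1}I+V_j)^{-1}.
\]
Raising $\Lambda_j$ to $\Lambda_{j+1}$ lowers the log-determinant by at least $2\psi/(c_1s)$. By (\ref{rec}) and (\ref{con}), passing from $V_j$ to $V_{j+1}$ then raises it by
\[
\log\Big(1+\frac{t_j^T(\Lambda_{j+1}I+V_j)^{-1}t_j+\Lambda_{j+1}^{-1}}{z_j}\Big)\le\log\Big(1+\frac{2\psi+C\ell}{z_j}\Big).
\]
By (\ref{z}), the net increase is at most $C\ell/s$ when $s\ge\ell$. At each of the at most $\ell$ other times it is at most $C\ell$, because $\psi\le n$. Hence $\Psi_j\le C\ell^2$. This bounds $\|V_j\|$. Moreover each eigenvalue of $V_j$ above $n\Lambda_j$ contributes at least $\ell$ to $\Psi_j$, so there are at most $C\ell$ of them.\qed

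\medskip
The second lemma returns from $X_j$ to $R$. It asks for a bound on $X_j^+$ only where the weights are about to drop, which will matter in the next section. Fix a constant $C_0\ge1$, and call a pair $(J,h)$ {\em separated\/} if
\[
1\le J\le\min(h,n),\qquad h\le m,\qquad \tau_{2h-J+1}\le n^{-C_0}\tau_J .
\]

\claim{Lemma 3.}{Let $L\ge1$. Suppose that for each separated pair, w.o.p.\ $\|X_J^+\|\le L$. Then w.o.p.\ QRCP reveals the rank within $n^CL^2$.}

{\em Proof.} It is enough to show that
\begin{equation}\label{two}
\smin(R_{11})\ge\frac{\tau_k}{n^CL}\quad(k\ge1),\qquad r_{k+1}\le n^CL\,\tau_{k+1}\quad(k\ge0).
\end{equation}
Indeed, (\ref{tail}) then gives the first of the three required inequalities. The second follows from $\|R_{22}\|\le\sqrt n\,r_{k+1}$ and $\sigma_{k+1}(A)\ge\tau_{k+1}/(n^CL)$, which is (\ref{two}) at $k+1$. For the third, divide row $i$ of $R$ by $r_i$ to get a matrix $U$ with entries at most $1$ in size. Then $R_{11}^{-1}R_{12}=U_{11}^{-1}U_{12}$. Column $i$ of $U_{11}^{-1}$ has norm at most $r_i$ divided by the least singular value of the leading $i\times i$ block of $R$, and this ratio is at most $n^CL^2$.

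For the first bound in (\ref{two}), let $h\ge k$ be least with $\tau_{h+1}\le n^{-C_0}\tau_k$. Then $(k,h)$ is separated and $\tau_h\ge n^{-C_0}\tau_k$. If $d_h\ge\tau_h/n^2$, we use $\smin(R_{11})\ge d_h\smin(X_k)\ge d_h/L$. Otherwise $\|D_{>h-1}^2\|_F\le\tau_h^2/n^2$, so by (\ref{con}) the Gram matrix of $D_{>h-1}G$ is within $C\ell\tau_h^2/n$ of $\tau_h^2I$. Then every set of columns of $A$ has least singular value at least $\tau_h/2$.

For the second bound, let $h\ge0$ be least with $\tau_{h+1}\le n^{C_0}\tau_{k+1}$, so that $h\le k$. If $h=0$, use $r_{k+1}\le n\tau_1$. Otherwise put $J=\max(2h-k,0)$ and $a=h-J$, so that $J+2a\le k$. If $J\ge1$, the pair $(J,h)$ is separated.

When $a\ge1$, take the first $h$ entries of the $2a$ pivots chosen after time $J$ and project them on the orthogonal complement of the range of $X_J$. This gives an $a\times2a$ matrix. Its least singular value is at least $a^{-1/2}$ times the least distance from a row to the span of the other rows. For a Gaussian matrix each squared distance is $\chi^2_{a+1}$, and $\Prob(\chi^2_{a+1}\le\varepsilon^2)\le\varepsilon^{a+1}$. So by Lemma 1 the least singular value is w.o.p.\ at least $n^{-C}$.

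Solving first with these $2a$ columns and then with $X_J$, we find $w$ with $\|w\|\le n^CL$ such that $y_k-G_kw$ vanishes in its first $h$ entries. By (\ref{tail}), $r_{k+1}\le n\tau_{h+1}(1+\|w\|)$, as required.\qed

\medskip
We record one more consequence of Lemma 2, with $h=j$. In the definition of $F_j[e_i]$, take the $w$ that cancels the first $j$ entries, and sum over $i$. This gives
\begin{equation}\label{trace}
\tr F_j\le\tau_{j+1}^2+\|D_{>j}G\|_F^2\|X_j^{-1}\|^2\le e^{C\ell^2}\tau_{j+1}^2 .
\end{equation}

\section{Second theorem: \boldmath$n^{\log\log n}$ for every covariance}

\claim{Theorem 2.}{Let QRCP be applied to a random matrix. With overwhelming probability it reveals the rank within $n^{C\log\log n}$.}

The argument of the last section allows every pivot to exceed its typical contribution to (\ref{rec}) by a factor $\log n$. We shall reduce this factor to $\log\log n$ at most times. The free columns are normal vectors confined to a symmetric convex set, and confinement can only make the contribution smaller. This remains true, up to a constant, if their distribution is weighted by a mild exponential of the squared residual. The pivot behaves like a sample from the weighted distribution, unless a crowd of other columns is nearly tied with it.

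\medskip
{\em Proof.} By Lemma 3, it is enough to fix a separated pair $(J,h)$ and show that w.o.p.\ $\|X_J^+\|\le e^{C\ell\log\ell}$. The constant $C_0$ is chosen in step 3. We make no attempt to economize on powers of $\ell$.

\head{Step 1. Reduction to a count.} Put $f_j=1+\tr V_j$ and $b_j=\|t_j\|^2/f_j$. Then $\|X_J^+\|^2\le f_J$, and $b_j=H_j[y_j]$ for a matrix $H_j\succeq0$ that is determined at time $j$ and has $\tr H_j\le1$. By (\ref{rec}) and (\ref{con}),
\begin{equation}\label{f}
f_{j+1}\le f_j\Big(1+\frac{1+b_j}{z_j}\Big),\qquad b_j\le C\ell .
\end{equation}
By (\ref{z}), a time with $s\ge\ell$ adds at most $C\ell/s$ to $\log f_j$, and a time with $s<\ell$ adds at most $C\log\ell+C\ell/s$. So the times $j\ge J-\ell^{400}$ add at most $C\ell\log\ell$ altogether, and we may assume $J>\ell^{400}$.

Put $\tau_*=\tau_{J-p+1}$. Lemma 4 of the Appendix supplies a nonrandom time $j_1<J$ such that w.o.p.\ $f_{j_1}\le n^C$, and such that $\tau_{j+1}\le e^{2\ell^3}\tau_*$ for $j\ge j_1$. It remains to treat the times $j_1\le j<J-\ell^{400}$. For $S$ a power of $2$, those among them with $S\le h-j<2S$ form {\em scale $S$}. There are at most $C\ell$ nonempty scales. Each contains at most $S$ times and has $S\ge\ell^{400}/2$. We claim that w.o.p.
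\begin{equation}\label{goal}
b_j\le320\log\ell\quad\text{at all but $CS/\ell$ times of scale $S$.}
\end{equation}
By (\ref{f}) and (\ref{z}), each scale then adds at most $C\log\ell$ to $\log f_j$, and the theorem follows. The claim is trivial if $S>n\ell$, so assume $S\le n\ell$.

\head{Step 2. Stretches.} By (\ref{low}), (\ref{trace}) and (\ref{con}), at the times in question
\begin{equation}\label{range}
\tfrac12\tau_*^2\le\rho_j\le e^{C\ell^3}\tau_*^2,\qquad \tr F_j\le e^{C\ell^3}\tau_*^2 .
\end{equation}
For $\rho$ a power of $2$, the times of the scale with $\rho\le\rho_j<2\rho$ form an interval, since $\rho_j$ is nonincreasing. We call it a {\em stretch}. By (\ref{range}), only $C\ell^3$ nonrandom values of $\rho$ need be considered. So it suffices to fix $\rho$ and prove (\ref{goal}) in its stretch with $CS/\ell^4$ exceptions. Put
\[
u=\rho/S,\qquad\theta=\ell^8u,\qquad N=\lceil\ell^{32}\rceil,
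\]
and split $F_j=B_j+W_j$ spectrally, with $B_j$ carrying the eigenvalues $\le\theta$ and $W_j$ the larger ones.

\head{Step 3. The large eigenvalues rarely matter.} Discard the first $\lceil S/\ell^5\rceil$ times of the stretch. By Lemma 5 of the Appendix, at all later times at most $p$ eigenvalues of $F_j$ exceed $\theta_0=\ell^7u$. Call such a later time {\em tame\/} if $W_j[y_j]\le\theta$. We show that all but $CS/\ell^4$ times of the stretch are tame.

Let $\Phi_j=\sum_i\log^+(\lambda_i(F_j)/\theta_0)$. After the discarded times, $\Phi_j\le Cp\ell^3\le C\ell^4$ by (\ref{range}). By (\ref{upd}), the nonzero eigenvalues of $F_{j+1}$ are those of the compression of $F_j$ to $\xi^\perp$, where $\xi=F_j^{1/2}y_j/\sqrt{\rho_j}$ is a unit vector. Let $\tilde F$ be $F_j$ with every eigenvalue below $\theta_0$ raised to $\theta_0$. The compression of $\tilde F$ dominates both that of $F_j$ and $\theta_0I$, and its determinant is $(\xi^T\tilde F^{-1}\xi)\det\tilde F$. Therefore
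\[
e^{\Phi_{j+1}-\Phi_j}\le\theta_0\,\xi^T\tilde F^{-1}\xi\le1-\Big(1-\frac{\theta_0}\theta\Big)\frac{W_j[y_j]}{\rho_j}.
\]
So $\Phi_j$ never increases, and it drops by at least $\theta/(4\rho)=\ell^8/(4S)$ whenever $W_j[y_j]>\theta$. This happens at most $CS/\ell^4$ times.

Tame times have two further properties. First, $\rho_j-\theta\le B_j[y_j]\le\rho_j$ and $\|B_j\|_F^2\le\theta\tr B_j$. So (\ref{con}) gives $\tr B_j\le C\rho$, and then $|B_j[g]-\tr B_j|\le C\ell\sqrt{\theta\rho}$ for every free $g$. Since $W_j[g]\le\rho_j-B_j[g]$, it follows that
\begin{equation}\label{tame}
|\tr B_j-\rho_j|\le C\ell^5\rho/\sqrt S,\qquad W_j[g]\le C\ell^5\rho/\sqrt S\quad\text{for all free }g .
\end{equation}

Second, $F_j$ is nearly of rank $5S$. Put $h'=\min(2h-J,m)$, so that $h'-j\le4S$. By Lemma 2, the first $h'$ rows of $G_j$ have at least $j-p$ singular values $\sigma\ge n^{-C}$. If $x$ and $w$ are corresponding left and right singular vectors, with $x$ padded by zeros, then $F_j[x]\le\|D_{>h'}G_jw\|^2/\sigma^2$. Also $F_j[e_i]\le d_i^2$ for $i>h'$. These vectors $x$ and $e_i$ are orthonormal and span a space of codimension at most $5S$. By (\ref{tail}), the trace of $F_j$ on it is at most $n^C\tau_{h'+1}^2$, where $C$ does not depend on $C_0$. Since $(J,h)$ is separated and $\rho\ge\tau_J^2/4$, a large enough $C_0$ ensures that $\sum_{i>5S}\lambda_i(F_j)\le\rho/4$. By (\ref{tame}), some $5S$ eigenvalues of $B_j$ then sum to at least $\rho/2$, whence
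\begin{equation}\label{flat}
v_j^2:=\tr B_j^2\ge\rho u/20 .
\end{equation}

\head{Step 4. Crowds are rare.} Call a free column $g$ {\em near\/} at time $j$ if
\[
W_j[g]\le\theta\qquad\text{and}\qquad B_j[g]\ge B_j[y_j]-4\ell\theta,
\]
and call the time {\em crowded\/} if at least $2N$ columns are near. Lemma 6 of the Appendix deduces from (\ref{tame}) and (\ref{flat}) that w.o.p.\ at most $CS/\ell^4$ tame times of the stretch are crowded.

\head{Step 5. Without a crowd there is little bias.} Condition on the indices and entries of the first $j$ pivots. These were the winners exactly when they beat one another in the right order and every other column lies in
\[
K=\{g:\ F_i[g]\le\rho_i\ \text{ for all }i<j\}.
\]
So the free columns are independent standard normal vectors conditioned on the symmetric convex set $K$. The corresponding fact for elimination is used in \cite{ht,urs}.

Drop the subscripts on $B_j$, $W_j$, $H_j$. Let $\mu(E)$ be the conditional expected number of free columns that lie in $E$ and satisfy $W[g]\le\theta$. Thus $\mu$ is a multiple of Gaussian measure restricted to a symmetric convex set, and its mass is at most $n$. Put
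\[
x_j=\inf\{x:\ \mu(B>x)\le4N\}\in[-\infty,\infty).
\]
Then $\mu(B>x_j)\le4N$. If $x_j$ is finite, then also $\mu(B\ge x_j)\ge4N$, so with probability at least $1-e^{-N/2}$ there are $2N$ free columns with $W[g]\le\theta$ and $B[g]\ge x_j$. If the time is not crowded, one of them is not near. Hence w.o.p., at every tame uncrowded time with $b_j>\beta:=320\log\ell$, the following event occurs:
\[
\mathcal E_j:\qquad W[y_j]\le\theta,\qquad B[y_j]>x_j+4\ell\theta,\qquad H[y_j]>\beta .
\]

We now bound its conditional probability. Weighting Gaussian measure by $e^{B[g]/4\theta}$ gives a multiple of a centered Gaussian measure with covariance at most $2I$. Under that measure $\mathbb E\,e^{H[g]/8}\le\sqrt2$, because $\tr H\le1$. Royen's Gaussian correlation inequality \cite{roy} states that any two closed symmetric convex sets are positively correlated under a centered Gaussian measure. Apply it to $\{H\le\beta\}$ and $K\cap\{W\le\theta\}\cap\{B\le x\}$. For every $x$ we obtain
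\begin{align*}
\mu(x-4\theta<B\le x,\ H>\beta)&\le e\int_{B\le x,\,H>\beta}e^{(B-x)/4\theta}\,d\mu\\
&\le\sqrt2\,e^{1-\beta/8}\int_{B\le x}e^{(B-x)/4\theta}\,d\mu .
\end{align*}
Sum over the multiples $x$ of $4\theta$ that exceed $x_j+4\ell\theta$. The summed integrand is at most $2$ everywhere, and at most $2e^{-\ell}=2/n$ where $B\le x_j$. So the conditional probability of $\mathcal E_j$ is at most
\[
\mu(B>x_j+4\ell\theta,\ H>\beta)\le C\ell^{-40}(4N+1)\le\ell^{-5}.
\]
The event $\mathcal E_j$ is determined at time $j+1$. By the Chernoff bound for adapted events, w.o.p.\ it occurs at no more than $2S/\ell^5$ times of the scale. Together with steps 3 and 4, this proves (\ref{goal}).\qed

\section{Conjecture: \boldmath$n^{O(1)}$ for every covariance}

Theorem 2 falls short of a polynomial bound, which we believe to be the truth.

\claim{Conjecture.}{Let QRCP be applied to a random matrix. With overwhelming probability it reveals the rank within $n^C$.}

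The factor $\log\log n$ enters our proof twice. It is the logarithm of the crowd size in step 5, and it is the price of treating the last $\ell^{400}$ times adversarially in step 1. A proof along these lines would have to remove both.

For the entry at which Kahan's example fails, the last diagonal entry of a square matrix, a polynomial bound is easy. One adapts Trefethen's argument for the last pivot of elimination \cite{tre}. Let $m=n$ and fix an integer $a>M$. Since $|r_{ij}|\le r_i$, the last $a$ rows of $R^{-1}$ have norm at most $a2^a/r_n$. Hence $a$ entries of $A^{-1}e_n=G^{-1}e_n/d_n$ are at most this large. But $G^{-1}e_n$ has a uniformly distributed direction and w.o.p.\ has norm at least $1/n$. So, except with probability $O(n^{-a})$, it does not have $a$ entries smaller than $n^{-4}$. Thus $r_n\le Cn^4d_n$. Since $\sigma_n(A)\ge d_n\smin(G)\ge d_nn^{-C}$ w.o.p., we conclude that $r_n\le n^C\sigma_n(A)$.

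\section{Discussion}

Cholesky factorization of $A^TA$ with complete pivoting produces the same $R$. Theorem 2 therefore also bounds $\|R_{11}^{-1}R_{12}\|$ in that setting, where Higham identified it as the quantity governing stability for semidefinite matrices \cite{hig}. The same matrix holds the coefficients of the interpolative decomposition computed by QRCP. The theorem says that at every rank these coefficients are nearly polynomially bounded and the error is within a nearly polynomial factor of optimal, without oversampling or corrective interchanges.

The limitations should be kept in view. The results concern exact arithmetic, and they are asymptotic, with constants far too large to predict the factors seen in experiments. We prescribe the covariance of the columns, whereas the experiments in \cite{hig,ste} prescribe the singular values exactly, and we have not treated that ensemble. Finally, the columns have mean zero. This is what makes the set $K$ symmetric about the center of the distribution, so Theorem 2 says nothing about small perturbations of a given matrix.

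\section*{Appendix}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

The first lemma lets us start the proof of Theorem 2 at a time after which the weights span a limited range. Its last step, in which fresh Gaussian rows remove a few small singular values, is a device from \cite{ht}, also used in \cite{urs}.

\claim{Lemma 4.}{Let $p<J\le\min(h,n)$ and $J'=J-p$. Let $j_1$ be the largest $j\in[1,J']$ with $d_j\ge e^{\ell^3}d_{J'+1}$, or $0$ if there is none. Then $\tau_{j+1}\le e^{2\ell^3}\tau_{J'+1}$ for $j\ge j_1$, and w.o.p.\ $f_{j_1}\le n^C$.}

{\em Proof.} For $j\ge j_1$ we have $\tau_{j+1}^2\le ne^{2\ell^3}d_{J'+1}^2+\tau_{J'+1}^2$, which gives the first assertion. For the second, assume $j_1\ge1$. Delete rows $J'+1,\dots,J$ of $A$ to get a random matrix $A'$, with residual forms $F_j'$. We show that w.o.p.\ $A$ and $A'$ have the same first $j_1$ pivots.

Let $j<j_1$. For standard normal $g$, the probability that $F_j'[g]$ lies in a given interval of length $\varepsilon\lambda_1(F_j')$ is at most $\sqrt\varepsilon$, as one sees by conditioning on all but the top eigencoordinate. Also $\lambda_1(F_j')\ge d_{j+1}^2$. By Lemma 1 at time $j+1$, the winner in $A'$ therefore leads every other free column by at least
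\[
n^{-C}d_{j+1}^2\ge n^{-C}e^{2\ell^3}d_{J'+1}^2 .
\]
Now suppose the first $j$ pivots agree, and restore the deleted rows. No squared residual decreases. By Theorem 1, the least-squares coefficients of every free column in $A'$ have norm at most $e^{C\ell^2}$. Using the same coefficients in $A$ shows that no squared residual increases by more than $e^{C\ell^2}d_{J'+1}^2$. So the winner is unchanged, and the induction continues.

Let $X'$ and $Y$ be rows $1,\dots,J'$ and rows $J'+1,\dots,J$ of $G$, restricted to the first $j_1$ pivots of $A'$. W.o.p.\ both are row blocks of $X_{j_1}$. Given $A'$, the matrix $Y$ is Gaussian with $p$ rows. By Lemma 2, the right singular vectors of $X'$ with singular values below $n^{-C}$ span a space of dimension at most $p$. W.o.p.\ $Y$ has least singular value at least $n^{-C}$ on this space, and $\|Y\|\le n$. If a unit vector $w$ is farther than $n^{-C-2}$ from the space, then $\|X'w\|\ge n^{-2C-2}$. Otherwise $\|Yw\|\ge n^{-C}/4$. So $\|X_{j_1}^+\|$ is polynomially bounded.\qed

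\medskip
The next lemma uses three standard facts about a Gaussian matrix $Y$ with $t$ columns \cite{ds,hmt}. For fixed $P$, $\mathbb E\|PY\|\le\|P\|_F+\sqrt t\,\|P\|$. If $Y$ has $a\le t$ rows, then $\mathbb E\,\smin(Y)\ge\sqrt t-\sqrt a$. A $1$-Lipschitz function of $Y$ deviates from its mean by more than $x$ with probability at most $2e^{-x^2/2}$.

\claim{Lemma 5.}{If $t\ge4p$ and $j+t\le\min(m,n)$, then w.o.p.\ $\lambda_{p+1}(F_{j+t})\le C\ell\rho_j/t$.}

{\em Proof.} Put $a=\lfloor t/2\rfloor$. Let the columns of $U$ be the top $a$ eigenvectors of $F_j$, and let $F$ be the part of $F_j$ orthogonal to them. By (\ref{low}), $\tr F\le2\rho_j$ and $\|F\|\le2\rho_j/(a-p)\le C\rho_j/t$. Let $Y$ consist of the next $t$ pivots. By Lemma 1, we may treat $Y$ as Gaussian in events of probability $n^{-Ct}$. The first and third facts then give $\|F^{1/2}Y\|^2\le C\ell\rho_j$.

The root sum of squares of the $p$ smallest singular values of the $a\times t$ matrix $U^TY$ is a $1$-Lipschitz function of $Y$. Its Gaussian mean is at least $\sqrt p\,(\sqrt t-\sqrt a)\ge0.29\sqrt{pt}$. It is therefore below $0.1\sqrt{pt}$ with probability at most $2e^{-cpt}\le n^{-Ct}$. So w.o.p.\ at most $p$ singular values of $U^TY$ are below $0.1\sqrt t$.

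For $x$ in a subspace of codimension at most $p$, we can thus solve $U^TYw=U^Tx$ with $\|w\|\le10\|x\|/\sqrt t$. Then
\[
F_{j+t}[x]\le F_j[x-Yw]=F[x-Yw]\le C\ell\rho_j\|x\|^2/t,
\]
and the minimax principle completes the proof.\qed

\medskip
The idea of the last lemma is that a crowd scatters. After a few steps some member has lost less of its residual than the average, so the maximum residual has fallen more slowly than the average too. This cannot happen often, since the column that ends in the lead has itself lost nearly the average amount.

\claim{Lemma 6.}{In the setting of section 4, w.o.p.\ at most $CS/\ell^4$ tame times of a stretch are crowded.}

{\em Proof.} Put $T=\lceil\ell^{30}\rceil$, $\eta=\ell^{-70}$ and $\delta=T\ell^4/S$, and recall that $S\ge\ell^{400}/2$. Cut the stretch into windows of $T$ consecutive times, the last perhaps shorter. Since $\rho_j$ falls by less than $\rho$ in all, the windows in which it falls by more than $\delta\rho$ contain at most $T/\delta=S/\ell^4$ times. It is enough to show that every other window contains at most $T/\ell^4$ tame crowded times. Fix such a window.

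For tame $j$ put $q_j=v_j^2/\rho_j$, so that $q_j\ge u/40$ by (\ref{flat}). The sum $\sum_i\min(\lambda_i(F_j),\theta)^2$ differs from $v_j^2$ by at most $p\theta^2$, and by interlacing it changes by at most $\theta^2$ per step. Since $(T+p)\theta^2/v_j^2\le C\ell^{46}/S$, the numbers $q_j$ at the tame times of the window agree up to factors $1+O(\eta)$.

Let $j<j'$ be times of the window with $j$ tame. Put $k=j'-j$ and $Y=(y_j,\dots,y_{j'-1})$, and drop the subscript $j$ on $B$, $W$, $v$, $q$. The matrix $\Gamma=Y^TF_jY$ is the Gram matrix of a $k\times k$ diagonal block of $R$. Each column of this block has squared norm at most $\rho_j$, and its diagonal entry has square at least $\rho_j-\delta\rho$. So the block is within $C\sqrt{T\delta\rho}$ of $\sqrt{\rho_j}\,I$, and
\begin{equation}\label{dec}
F_j-F_{j'}=F_jY\Gamma^{-1}Y^TF_j,\qquad \|\Gamma-\rho_jI\|\le\eta\rho_j .
\end{equation}
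Next apply (\ref{con}) to $B^2$, noting that $\|B^2\|_F\le\theta v$ and $\theta/v\le C\ell^8/\sqrt S$. For any matrix $Z$ made of at most $N$ columns that are free at time $j$, this gives
\begin{equation}\label{gram}
\|Z^TB^2Z-v^2I\|\le CN\ell\theta v\le\eta v^2 .
\end{equation}

We first bound $\rho_{j'}$ from above. The $k$ nonzero eigenvalues of $F_j-F_{j'}$ are those of $\Gamma^{-1/2}Y^TF_j^2Y\Gamma^{-1/2}$. Since $F_j^2\succeq B^2$, they are at least $(1-2\eta)q$ by (\ref{dec}) and (\ref{gram}). Apply (\ref{con}) at time $j'$ to the projector on the range of $F_j-F_{j'}$ and the column $y_{j'}$. Since $F_j[y_{j'}]\le\rho_j$, we get
\begin{equation}\label{up}
\rho_{j'}\le\rho_j-kq+C\sqrt{k\ell}\,q .
\end{equation}

We next show that if $j$ is crowded and $k\ge\ell^{20}$, then
\begin{equation}\label{down}
\rho_{j'}\ge\rho_j-kq+\tfrac14\sqrt k\,q .
\end{equation}
Consider the columns that are free at time $j$, are not in $Y$, and have $W[g]\le\theta$. Let $Z$ consist of the $N$ of them with the largest $B[g]$. These are near, because $k\le N$. They are selected without reference to the entries of $Y$, so Lemma 1 allows us to treat $Y$ as Gaussian given $Z$, at the price of a factor $n^k$. We need do so only when $Z$ satisfies (\ref{gram}).

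For Gaussian $Y$, the $k$ columns of $Z^TBY$ are independent normal vectors with covariance $Z^TB^2Z$. Their joint density is at most $((1+\eta)/(1-\eta))^{Nk/2}\le2$ times that of $Nk$ independent $N(0,(1+\eta)v^2)$ variables. For large $k$, $\Prob(\chi_k^2\le k-\sqrt k)\ge1/5$ by the central limit theorem. Hence, except with probability $2n^k(4/5)^N\le e^{-cN}$, some column $g$ of $Z$ has
\[
\|Y^TBg\|^2\le(1+\eta)v^2(k-\sqrt k).
\]
By the Cauchy--Schwarz inequality, (\ref{tame}) and (\ref{flat}), each entry of $Y^TWg$ is at most $(C\ell^5\rho\theta/\sqrt S)^{1/2}\le\eta v$ in size. So (\ref{dec}) gives
\[
F_j[g]-F_{j'}[g]\le(1+C\eta)(k-\sqrt k)\,q\le kq-\tfrac12\sqrt k\,q .
\]
On the other hand $g$ is near and $j$ is tame, so $F_j[g]\ge\rho_j-5\ell\theta\ge\rho_j-200\ell^9q$. Since $g$ is still free at time $j'$ and $\sqrt k\ge\ell^{10}$, this proves (\ref{down}).

Finally, go through the tame crowded times of the window in order, keeping each one that is at least $\ell^{20}$ after the last one kept. Suppose $\nu+1$ times are kept. Add the inequalities (\ref{down}) for consecutive kept times, and compare with (\ref{up}) for the first and the last. The terms $kq$ cancel up to $O(T\eta q)$, leaving $\nu\ell^{10}\le C\sqrt{T\ell}$. The number of tame crowded times in the window is therefore at most $(\nu+1)\lceil\ell^{20}\rceil\le C\ell^{25.5}\le T/\ell^4$.\qed

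\end{document}
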